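\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}


\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Event}{\mathcal{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\val}{val}

\title[Singularity beyond the leading term]{Singularity of random Bernoulli matrices\\ beyond the leading term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n\times n$ matrix of independent uniform signs is singular with probability
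$$
4\binom n2\Big(\frac12\Big)^n+16\binom n4\Big(\frac38\Big)^n+64\binom n6\Big(\frac5{16}\Big)^n
+256\binom n8\Big(\frac{35}{128}\Big)^n
$$
up to an error of at most $(1/4+o(1))^n$. This confirms a conjecture of Kahn, Koml\'os and Szemer\'edi on the second term. We also treat other discrete distributions, and deduce the Kalai--Linial--Odlyzko conjecture on spans of sign vectors.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_n$ be an $n\times n$ matrix of independent uniform signs, and let $P_n$ be the probability that it is singular. The simplest cause of singularity is a linear relation among a few rows or a few columns. How unlikely is it that $M_n$ is singular for any other reason?

Koml\'os \cite{Komlos} proved that $P_n\to0$, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved that the decay is exponential. After improvements by Tao and Vu \cite{TV1,TV2} and by Bourgain, Vu and Wood \cite{BVW}, the rate $P_n=(1/2+o(1))^n$ was found by Tikhomirov \cite{Tikh}. Jain, Sah and Sawhney \cite{JSS} determined the leading term of the singularity probability for every finitely supported distribution which is not uniform on its support. The uniform case was recently settled by Hu, Song and Wu \cite{HSW}. For signs their result reads
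\begin{equation}\label{eq: HSW}
P_n=4\binom n2 2^{-n}+O_\varepsilon\big(n^{1+\varepsilon}2^{-n}\big),
\end{equation}
and this is the most precise estimate we are aware of.

Kahn, Koml\'os and Szemer\'edi \cite[Section~1.1]{KKS} proposed that the next term comes from relations of length four:
\begin{equation}\label{eq: conj}
P_n-4\binom n2 2^{-n}=(1+o(1))\,16\binom n4\Big(\frac38\Big)^n.
\end{equation}
Arratia and DeSalvo \cite{AD} extended this to a conjectural expansion to all exponential orders, and proved the corresponding lower bound for its first eight terms. We prove \eqref{eq: conj}, together with the two terms that follow it.

For a finitely supported random variable $\xi$, let $M_n(\xi)$ be the $n\times n$ matrix whose entries are independent copies of $\xi$, and let $H(\xi):=-\sum_s\Prob\{\xi=s\}\log\Prob\{\xi=s\}$ be the entropy. Our main result is the following.

\begin{theoremA}
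Let $\xi$ be a non-constant random variable which takes either finitely many rational values or two real values. There is an integer $k_\xi$ such that for every $\varepsilon>0$ and all $n\geq n_{\xi,\varepsilon}$,
$$
\Prob\left\{\begin{array}{c}\mbox{$M_n(\xi)$ is singular, but any $k_\xi$ of its rows and}\\
\mbox{any $k_\xi$ of its columns are linearly independent}\end{array}\right\}
\leq\big(e^{-2H(\xi)}+\varepsilon\big)^n.
$$
\end{theoremA}

The theorem covers all the shifted Bernoulli matrices $B_n(p)+s\,1_n1_n^\top$, $0<p\leq1/2$, for which \cite{Tikh} bounds the singularity probability by $(1-p+\varepsilon)^n$. For them $e^{-2H(\xi)}=p^{2p}(1-p)^{2(1-p)}\leq(1-p)^2$, so that bound is at least squared once relations of bounded length are set aside. For signs, the short relations that matter are easily listed.

\begin{cor}\label{cor: expansion}
For every $\varepsilon>0$,
\begin{align*}
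P_n={}&4\binom n2\Big(\frac12\Big)^n+16\binom n4\Big(\frac38\Big)^n+64\binom n6\Big(\frac5{16}\Big)^n\\
&+256\binom n8\Big(\frac{35}{128}\Big)^n+O_\varepsilon\Big(\Big(\frac14+\varepsilon\Big)^n\Big).
\end{align*}
\end{cor}

The proof gives the first four assertions of \cite[Conjecture~1]{AD}. The constant $1/4$ in the remainder cannot be lowered, because by \cite[Theorem~1]{AD} the remainder is at least $cn^54^{-n}$ for large $n$.

A second consequence is the Kalai--Linial--Odlyzko conjecture.

\begin{cor}\label{cor: span}
Let $X_1,\dots,X_r$ be independent and uniform on $\{-1,1\}^n$. Uniformly in $3\leq r\leq n-1$, the probability that their span contains a sign vector other than $\pm X_1,\dots,\pm X_r$ equals
$$
4\binom r3\Big(\frac34\Big)^n+O\Big(n^5\Big(\frac58\Big)^n\Big).
$$
\end{cor}

This asymptotic was obtained by Odlyzko \cite{Odlyzko} for $r\leq n-10n/\log n$, and in \cite{KKS} for $r\leq n-C$. For $r=n-1$, Xie \cite{Xie} showed that the probability decays faster than any power of $n$. The full range was claimed in \cite{Irmatov}, but \cite{Xie} reports unresolved issues in that argument.

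Our method is arithmetic and concerns exact singularity only. We do not improve the lower tail estimates for the smallest singular value in \cite{Tikh,HSW,HC,Gong}.

\section{Proof strategy}\label{s: strategy}

We describe the argument for signs. In \cite{Tikh}, and later in \cite{JSS,HSW}, one exposes $n-1$ columns and bounds the probability that the last one falls into their span. The span contains the exposed columns and their negatives, so this probability is typically at least $2(n-1)2^{-n}$. The error in \eqref{eq: HSW} is close to that limit. We will obtain one factor of about $2^{-n}$ from a column, and a second one from a row.

Suppose that $M_n$ has rank $n-1$, and let $u,v$ be primitive integer vectors with $u^\top M_n=0$ and $M_nv=0$. The adjugate of $M_n$ is a non-zero integer multiple of $vu^\top$, so Hadamard's inequality gives
$$
\|u\|_\infty\|v\|_\infty\leq n^{n/2}.
$$
Thus one of the two vectors, say $u$, has size at most $n^{n/4}$. On the other hand, $u$ is the primitive normal to $n-1$ of the columns, and the normal to $n-1$ random vectors should be as large as a determinant, that is, of size $n^{n/2-o(n)}$. Singularity therefore forces an unlikely event before the last column is exposed. Our main technical result, Theorem~\ref{th: height}, bounds its probability. For signs it has the following consequence.

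\begin{theoremB}
The probability that $n-1$ independent uniform vectors in $\{-1,1\}^n$ span a hyperplane whose primitive integer normal $u$ satisfies $\|u\|_\infty\leq n^{n/3}$ is at most $(1/2+o(1))^n$.
\end{theoremB}

Let $B$ be the $n\times(n-1)$ matrix with these columns. The normal $u$ is the vector of maximal minors of $B$ divided by their greatest common divisor. So either this divisor is large, or all the minors are small. In the first case some row of $B$ lies in a lattice of index $n^{cn}$, and in the second case it lies in a very thin parallelepiped. In both cases the region belongs to a short list determined by the other rows. We encode the two kinds of regions by one object, called a {\it certificate}.

It remains to show that such a region contains only $e^{o(n)}$ sign vectors. If it contains more, then by the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, many of them lie in a subspace of small height whose dimension and codimension are both proportional to $n$. We rule this out by replacing some rows of the matrix with random points of that subspace. This step is in the spirit of the swapping arguments of \cite{KKS,TV2}.

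The greatest common divisor of the maximal minors was used for a related purpose by Xie \cite{Xie}, who showed that an additional sign vector in the span usually forces a large common divisor. His bound on the probability of this is polynomial, and is proved by different means.

For the factor coming from the column, we need to know that $u^\perp$ contains only $e^{o(n)}$ sign vectors, outside of an event of probability $4^{-n}$. Here we follow Tikhomirov's scheme of thresholds and ``inversion of randomness'' \cite{Tikh}, but work modulo powers of a fixed prime, which makes nets and rounding unnecessary. The counting step is a computation of a high Fourier moment. Such moments are used over the reals in \cite{HSW}, and counting of structured vectors modulo a prime appears in \cite{FJLS}.

The argument removes one row and one column, and we do not know how to remove more. The terms of the Arratia--DeSalvo expansion from the fifth onwards remain conjectural.

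\section{Preliminaries}\label{s: prelim}

Until Section~\ref{s: main}, the variable $\xi$ is integer valued, with finite support $S$, $|S|\geq2$. We write
$$
H:=H(\xi),\quad b:=\max_{s\in S}|s|,\quad \tau:=\min_{s\in S}\Prob\{\xi=s\},\quad g:=\gcd\{s-s':\;s,s'\in S\},
$$
and fix $\varepsilon\in(0,H/10)$. A {\it random} vector or matrix has independent entries distributed as $\xi$. Constants $c,C>0$ may depend on $\xi$, $\varepsilon$ and other parameters declared fixed, and $n$ is always large in terms of these. From now on $p$ denotes a prime and $\val_p$ the $p$--adic valuation, with $\val_p0=\infty$. We put $e(\theta):=e^{2\pi i\theta}$.

In any dimension, $\mu$ denotes the law of a random vector. A vector $x$ in $S^{n-1}$ or $S^n$ is {\it typical} if
$$
\mu(x)\leq e^{-(H-\varepsilon)n},
$$
and $\nu$ is the restriction of $\mu$ to the typical vectors (it is not renormalized). By Hoeffding's inequality applied to $\log\mu(x)$, a random vector is atypical with probability at most $e^{-cn}$. For signs all vectors are typical.

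The determinant of a lattice is its covolume in its own span, and the zero lattice has determinant $1$. The {\it height} of a rational subspace $W\subset\R^w$ is $\hgt W:=\det(W\cap\Z^w)$. The lattice generated by the rows of an integer matrix $A$ is denoted by $L_A$. By Hadamard's inequality, a determinant of order at most $n$ with entries in $S$ has absolute value at most $(b\sqrt n)^n<n!$. In particular, if it is non-zero then it has fewer than $n$ prime divisors.

We will use the following two published results.

\begin{theorem}[{Reverse Minkowski theorem, \cite[Theorem~1.2]{RS}}]\label{th: RM}
Let $\Lambda$ be a lattice of rank at most $n$ all of whose sublattices have determinant at least $1$. Then, with $t=10(\log n+2)$,
$$\sum_{y\in\Lambda}\exp(-\pi t^2\|y\|_2^2)\leq 3/2.$$
\end{theorem}

\begin{lemma}[{\cite[Corollary~3.1]{RV}}]\label{l: distance}
Let $X$ be a random vector in $\R^w$ and let $V$ be a fixed subspace of codimension at least $s+1$. Then $\Prob\{\dist(X,V)<c\sqrt s\}\leq 2e^{-cs}$.
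\end{lemma}

The result in \cite{RV} is stated for centered entries; we apply it to $X-\Exp X$ and the subspace $V+\R1_w$. The next lemma is due to Odlyzko \cite{Odlyzko}. Both parts hold because a point of a $d$--dimensional subspace is determined by $d$ suitable coordinates.

\begin{lemma}\label{l: odlyzko}
Let $V$ be a $d$--dimensional subspace of $\F^w$, where $\F$ is a field.
\begin{itemize}
\item[(a)] If $\F=\R$, or $\F=\F_p$ with $p>2b$, then $V$ contains at most $|S|^d$ points of $S^w$.
\item[(b)] A vector with independent coordinates, none of which takes any value with probability above $1-\tau$, lies in $V$ with probability at most $(1-\tau)^{w-d}$.
\end{itemize}
\end{lemma}

Let $\Delta\in[1,2b]$ be the difference of two elements of $S$, and let $\varphi(\theta):=\Exp\,e(\theta\xi)$. Since $|\varphi(\theta)|^2=\Exp\cos(2\pi\theta(\xi-\xi'))$ for an independent copy $\xi'$, we have
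\begin{equation}\label{eq: char}
|\varphi(\theta)|\leq\exp\big(-c\,\dist(\Delta\theta,\Z)^2\big).
\end{equation}
This gives a Littlewood--Offord estimate by the usual Fourier argument, cf.\ \cite{Halasz}.

\begin{lemma}\label{l: LO}
There is $C_0=C_0(\xi)$ with the following property. If $t_1,\dots,t_\ell\in\Z/q\Z$ all have additive order at least $T$, and $\xi_1,\dots,\xi_\ell$ are independent copies of $\xi$, then
$$\max_{y\in\Z/q\Z}\Prob\Big\{\sum_{i=1}^\ell t_i\xi_i=y\Big\}\leq C_0\big(\ell^{-1/2}+T^{-1}\big).$$
\end{lemma}
\begin{proof}
By Fourier inversion and H\"older's inequality, the probability is at most $\max_i q^{-1}\sum_{z\in\Z/q\Z}|\varphi(zt_i/q)|^\ell$. For uniform $z$, the point $\Delta zt_i/q$ is uniform on a subgroup of $\R/\Z$ of order $T'\geq T/\Delta$. By \eqref{eq: char}, the average is at most
$\frac1{T'}\sum_{j\in\Z}e^{-c\ell j^2/T'^2}\leq 1/T'+C\ell^{-1/2}$.
\end{proof}

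We now fix an integer $k\geq2$ so large that $2C_0k^{-1/2}\leq\eta:=e^{-4H-6}$ and
\begin{equation}\label{eq: atypical}
\Prob\{\mbox{more than $k$ of $n$ independent random vectors are atypical}\}\leq e^{-3Hn}
\end{equation}
in dimensions $n-1$ and $n$. This is possible since the probability is at most $(ne^{-cn})^{k+1}$. Set
$$
D:=k!\,b^k,\qquad Q_0:=kD,\qquad Q:={\rm lcm}(1,2,\dots,Q_0),
$$
and fix $\delta\in(0,1/4]$ with $Q_0^{2\delta}\leq2$. We call $v\in\Z^n$ {\it spread} if
$$
\big|\{i\leq n:\;\val_pv_i\leq\val_pQ\}\big|\geq\delta n\quad\mbox{for every prime $p$}.
$$
In particular, a spread vector has at least $\delta n$ non-zero coordinates. In the next two lemmas all primes are treated at once by means of the size of a non-zero minor, a device familiar from the study of random cokernels (see \cite{NW}).

\begin{lemma}\label{l: spread}
Let $M$ be a random matrix with $n$ columns and $n-1$ or $n$ rows. With probability at least $1-e^{-2Hn}$, either some $k$ columns of $M$ are linearly dependent, or every primitive $v\in\Z^n$ with $Mv=0$ is spread.
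\end{lemma}
\begin{proof}
Assume that any $k$ columns are independent, and that a primitive null vector $v$ violates the definition at a prime $p$. Let $q$ be the least power of $p$ exceeding $Q_0$. Then $v$ has fewer than $\delta n$ non-zero coordinates modulo $q$. Note that minors of order at most $k$ are bounded by $D$ in absolute value.

{\it Case $p\leq Q_0$.} Here $q\leq Q_0^2$. Let $I:=\{i:\;p^{\val_pv_i}\leq D\}$, and let $q'$ be the least power of $p$ exceeding $D$. The columns indexed by $I$ satisfy a relation modulo $q'$ with a coefficient prime to $p$. Hence $q'$ divides all their minors of order $|I|$. If $|I|\leq k$, these minors must vanish, contrary to the assumption. So at least $k$ coordinates of $v$ have order at least $q/D>k$ in $\Z/q\Z$.

By Lemma~\ref{l: LO}, a fixed vector with this property is orthogonal to a random row modulo $q$ with probability at most $\eta$. There are at most $Q_02^nQ_0^{2\delta n}$ choices for $p$ and $v\bmod q$. So this case has probability at most $Q_04^n\eta^{n-1}$.

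{\it Case $p>Q_0$.} Here $q=p$, and there is a set $I$ of fewer than $\delta n$ columns which is minimally dependent modulo $p$. As $p>D$, we have $|I|>k$. If these columns are dependent over $\Q$, then they are minimally dependent over $\Q$, and we replace $p$ by a fixed prime $p_n>n!$, modulo which all ranks agree with the ranks over $\Q$.

There is now a set $J$ of at most $2|I|\leq n/2$ rows such that the submatrix $M_{J\times I}$ has two properties. First, its kernel modulo $p$ is spanned by one vector with no zero coordinates. Second, either $p=p_n$, or $M_{J\times I}$ has a non-zero minor of order $|I|$, which is then divisible by $p$. Given $I$, $J$ and $M_{J\times I}$, there are thus at most $n$ choices of $p$. For each of them, every row outside $J$ must be orthogonal to the kernel vector modulo $p$, which has probability at most $\eta$ by Lemma~\ref{l: LO}. So this case has probability at most $n4^n\eta^{n/2-1}$.

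By the choice of $\eta$, the two bounds add up to less than $e^{-2Hn}$.
\end{proof}

We say that a non-singular $w\times w$ matrix $A$ with entries in $S$ is {\it $r$--regular} if
\begin{itemize}
\item[(i)] the group $g\cdot(\Z^w/L_A)$ can be generated by $r$ elements, and
\item[(ii)] some $w-r$ columns of $A$ span a parallelepiped of volume at least $w^{0.49w}$.
\end{itemize}

\begin{lemma}\label{l: regular}
Let $w$ be large and $w^{2/3}\leq r\leq w/\log w$. The probability that a random $w\times w$ matrix $A$ is non-singular and not $r$--regular is at most $e^{-cr^2}$.
\end{lemma}
\begin{proof}
Fix $s_0\in S$ and write $A=s_01_w1_w^\top+gA'$. The entries of $A'$ are integers bounded by $2b$, and are non-constant modulo every prime. If $A'$ has rank at most $w-r$ modulo $p$, then some $r$ rows lie in the span of the other $w-r$. By Lemma~\ref{l: odlyzko}(b) this has probability at most $2^w(1-\tau)^{r^2}$. All primes above $w!(2b)^w$ give the same rank. Since $r^2\geq w^{4/3}$, a union bound shows that with probability at least $1-e^{-cr^2}$ the corank of $A'$ is at most $r-1$ modulo every prime.

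In that case the Smith normal form gives $y_1,\dots,y_{r-1}$ which together with $L_{A'}$ generate $\Z^w$. Then
$$g\Z^w\subset L_A+\Z1_w+\Z y_1+\dots+\Z y_{r-1}.$$
A subgroup of an abelian group with $r$ generators also has $r$ generators, so (i) holds.

For (ii), call an index $i\leq w-\lceil r/2\rceil$ bad if the distance from column $i$ to the span of the previous columns is less than $c\sqrt{w-i}$. By Lemma~\ref{l: distance}, this has probability at most $e^{-c'r}$ given the previous columns. So more than $\lfloor r/2\rfloor$ indices are bad with probability at most $2^we^{-c'r^2/2}$. Otherwise $w-r$ of these indices are not bad, and the corresponding columns span a volume of at least $c^{w-r}\sqrt{(w-r)!}\geq w^{0.49w}$.
\end{proof}

\section{Random averaging modulo prime powers}\label{s: averaging}

In this section we show that the hyperplane orthogonal to a spread null vector contains few typical points.

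\begin{prop}\label{p: poor}
Let $M$ be a random $n\times n$ matrix. With probability at least $1-e^{-2Hn}$, every spread $v\in\Z^n$ with $Mv=0$ satisfies $\nu(v^\perp)\leq e^{-(H-3\varepsilon)n}$.
\end{prop}

Fix a prime $p>\max(Q,2b)$, and put $\sigma:=\varepsilon/\log(|S|/\tau)<1$. For $v\in\Z^n$ and $j\geq0$ define
$$
F_j(v):=p^j\,\nu\big\{x\in S^n:\;\langle x,v\rangle\equiv0\pmod{p^j}\big\}.
$$
This quantity depends only on $v$ modulo $p^j$, and $F_{j+1}(v)\leq pF_j(v)$. The first $j$ at which $F_j(v)$ becomes large will play the role of the threshold in \cite{Tikh}. The counting step is the following.

\begin{lemma}\label{l: count}
Fix an integer $a$ with $p^a\geq4C_0$. Let $j>a$, and assume that $q:=p^j\leq3pe^{(H-3\varepsilon)n}$. Then
$$
\big|\{v\in(\Z/q\Z)^n:\;F_j(v)-F_a(v)\geq1\}\big|\leq q^n\,(4C_0p^{-a})^{\sigma n/2}.
$$
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of elements of $\Z/q\Z$ of order greater than $p^a$. Then
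$$
F_j(v)-F_a(v)=\sum_{t\in\Omega}\sum_{x\in S^n}\nu(x)\,e\big(t\langle x,v\rangle/q\big).
$$
Take an even integer $\ell\in[\sigma n/2,\sigma n]$. By orthogonality of characters,
\begin{equation}\label{eq: moment}
q^{-n}\sum_v\big(F_j(v)-F_a(v)\big)^\ell
=\sum_{t\in\Omega^\ell}\nu^{\otimes\ell}\Big\{(x_1,\dots,x_\ell):\;\sum_{i=1}^\ell t_ix_i\equiv0\pmod q\Big\}.
\end{equation}
Split each $x\in S^n$ as $(x',x'')\in S^{n-\ell}\times S^\ell$. Let $\nu'$ be the restriction of $\mu$ to those $x'$ with $\mu(x')\leq\tau^{-\ell}e^{-(H-\varepsilon)n}$. Then $\nu\leq\nu'\otimes\mu$. For fixed $t\in\Omega^\ell$, the congruence $\sum t_ix_i''\equiv0$ consists of $\ell$ independent conditions. By Lemma~\ref{l: LO}, each has probability at most $2C_0p^{-a}$ when $n$ is large. Hence \eqref{eq: moment} is at most
$$
(2C_0p^{-a})^\ell\int\Big|\Big\{t\in(\Z/q\Z)^\ell:\;\sum_{i=1}^\ell t_ix_i'\equiv0\pmod q\Big\}\Big|\,d\nu'(x_1')\cdots d\nu'(x_\ell').
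$$

Let $I$ be the set of indices $i$ such that $x_i'$ lies in the span of $x_1',\dots,x_{i-1}'$ modulo $p$. The other vectors are independent modulo $p$, so a solution $t$ is determined by $(t_i)_{i\in I}$. The integrand is therefore at most $q^{|I|}$. We integrate over $x_\ell',\dots,x_1'$ in turn. By Lemma~\ref{l: odlyzko}(a), each integration contributes a factor of at most
$$
1+q\,|S|^\ell\tau^{-\ell}e^{-(H-\varepsilon)n}\leq1+3pe^{-\varepsilon n}\leq2.
$$
Thus \eqref{eq: moment} is at most $(4C_0p^{-a})^\ell$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p: poor}]
Fix $a$ so large that $3p\,e^{kH}(4C_0p^{-a})^{\sigma/2}\leq e^{-3H}$. A spread vector $v$ has at least $\delta n$ coordinates prime to $p$, and $p\nmid\Delta$. Hence \eqref{eq: char} gives
$$
F_a(v)\leq\sum_{t\in\Z/p^a\Z}\prod_{i=1}^n|\varphi(tv_i/p^a)|\leq1+p^a\exp(-c\delta np^{-2a})\leq2.
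$$
Suppose that $\nu(v^\perp)>e^{-(H-3\varepsilon)n}$. As $F_j(v)\geq p^j\nu(v^\perp)$, there is a least $j>a$ with $F_j(v)\geq3$. For this $j$ we have
\begin{equation}\label{eq: threshold}
F_j(v)-F_a(v)\geq1,\qquad F_j(v)\leq3p,
\end{equation}
and consequently $q:=p^j\leq3pe^{(H-3\varepsilon)n}\leq e^{Hn}$.

Fix such a $j$ and a class $v\in(\Z/q\Z)^n$ satisfying \eqref{eq: threshold}. The probability that at least $n-k$ rows of $M$ are typical and orthogonal to $v$ modulo $q$ is at most $n^k(3p/q)^{n-k}$. By Lemma~\ref{l: count}, the sum of these bounds over $v$ is at most
$$
n^k(3p)^nq^k(4C_0p^{-a})^{\sigma n/2}\leq n^ke^{-3Hn}.
$$
We sum over the $O(n)$ values of $j$ and add the probability in \eqref{eq: atypical}.
\end{proof}

\section{The height of a random normal}\label{s: height}

Throughout this section $m:=n-1$. Our goal is the following theorem.

\begin{theorem}\label{th: height}
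Let $B$ be a random $n\times m$ matrix. The probability that $B$ has rank $m$, and that the primitive vector $u\in\Z^n$ with $u^\top B=0$ is spread and satisfies $\|u\|_\infty\leq n^{n/3}$, is at most $e^{-(H-4\varepsilon)n}$.
\end{theorem}

The proof has three steps. We first construct certificates. We then show that a certificate of large weight concentrates on a subspace of small height. Finally, we deduce that the certificates arising from a random matrix contain few typical points.

Put $R:=n^5$. For $r,w\leq n$ and a rational $r\times w$ matrix $\Theta$, define
\begin{align*}
L(\Theta)&:=\{x\in\Z^w:\;\Theta x\in\Z^r\},\\
\Sigma(\Theta)&:=\{x\in S^w\cap L(\Theta):\;\|\Theta x\|_\infty\leq R\},\\
h(\Theta)&:=\det L(\Theta)\cdot\det\big(I_w+R^{-2}\Theta^\top\Theta\big)^{1/2}.
\end{align*}
We call $\Theta$ a {\it certificate} if $\Sigma(\Theta)$ spans $\R^w$, and we call $h(\Theta)$ its {\it weight}. A linear map is determined by its values on a basis. So for any basis $x_1,\dots,x_w$ of $\R^w$,
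\begin{equation}\label{eq: few}
\big|\{\Theta\in\Q^{r\times w}:\;x_1,\dots,x_w\in\Sigma(\Theta)\}\big|\leq(2R+1)^{rw}\leq e^{6rn\log n}.
\end{equation}

\begin{lemma}\label{l: certificates}
Let $w\leq n$, and let $A$ be an $r$--regular $w\times w$ matrix.
\begin{itemize}
\item[(a)] For every lattice $L$ with $L_A\subset L\subset\Z^w$ there is an $r\times w$ certificate $\Theta$ with $\Sigma(\Theta)\supset L\cap S^w$ and $h(\Theta)\geq g^{-w}\det L$.
\item[(b)] There is an $r\times w$ certificate $\Theta$ with
$$\Sigma(\Theta)\supset S^w\cap\{A^\top y:\;\|y\|_\infty\leq n^2\}\quad\mbox{and}\quad h(\Theta)\geq R^{-r}w^{0.49w}/|\det A|.$$
\end{itemize}
In both cases $\Sigma(\Theta)$ contains the rows of $A$.
\end{lemma}
\begin{proof}
The last assertion follows from the stated inclusions, and it shows that $\Sigma(\Theta)$ spans $\R^w$.

(a) Let $L^*$ be the dual lattice. The group $G:=L^*/\Z^w$ is isomorphic to $\Z^w/L$, which is a quotient of $\Z^w/L_A$. So $gG$ has $r$ generators. Let the rows of $\Theta$ be their representatives in $[0,1)^w$. Then $L(\Theta)\supset L$, and $\det L(\Theta)=|gG|\geq g^{-w}|G|$ because $G$ has $w$ generators. For $x\in S^w$ we have $\|\Theta x\|_\infty\leq bw\leq R$.

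(b) Every point of $\R^w$ is within distance $\rho:=bw^{3/2}$ of the lattice $A\Z^w$. Given a proper subspace, apply this to a vector of length $2\rho$ orthogonal to it. We obtain a point of $A\Z^w$ of length at most $3\rho$ at distance at least $1$ from the subspace. In this way we successively add vectors $z_1,\dots,z_r\in A\Z^w$ of length at most $3\rho$ to the $w-r$ columns from (ii), and get a basis of $\R^w$ of volume at least $w^{0.49w}$.

Let $Z$ have columns $z_1,\dots,z_r$, and let $\Theta:=(A^{-1}Z)^\top$. This is an integer matrix, so $L(\Theta)=\Z^w$. If $x=A^\top y$ with $\|y\|_\infty\leq n^2$, then $\|\Theta x\|_\infty=\|Z^\top y\|_\infty\leq3bn^4\leq R$. By the Cauchy--Binet formula,
$$
(\det A)^2\det(I_w+\Theta^\top\Theta)=\det(AA^\top+ZZ^\top)\geq w^{0.98w}.
$$
Finally, $\det(I_w+R^{-2}\Theta^\top\Theta)\geq R^{-2r}\det(I_w+\Theta^\top\Theta)$ since $\rank\Theta\leq r$.
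\end{proof}

The next lemma is the only place where Theorem~\ref{th: RM} is used. Set $\kappa:=(\log n)^{-5}$.

\begin{lemma}\label{l: subspace}
Fix $\alpha>0$. Let $r,w\leq n$, let $\Theta$ be an $r\times w$ certificate with $h(\Theta)\geq n^{\alpha n}$, and let $E\subset\Sigma(\Theta)$ be non-empty. There is a rational subspace $W\subset\R^w$, of dimension $d$, such that
\begin{itemize}
\item[(a)] $\mu(E\cap W)\geq e^{-\kappa n}\mu(E)$;
\item[(b)] with probability at least $e^{-2\kappa n^2}\mu(E)^d$, $d$ independent random vectors lie in $E$ and form a basis of $W$;
\item[(c)] $\hgt W\leq(\log n)^{6n}$;
\item[(d)] $d\leq w-\alpha n$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a subspace $W$ maximizing $e^{-\kappa\dim W}\mu(E\cap W)$. It is spanned by $E\cap W$, and for every subspace $W'$,
\begin{equation}\label{eq: stable}
\mu(E\cap W')\leq e^{-\kappa(d-\dim W')}\mu(E\cap W).
\end{equation}
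Taking $W'=\R^w$ gives (a). By \eqref{eq: stable}, a random vector falls into $E\cap W$ and avoids a given proper subspace of $W$ with probability at least
$$(1-e^{-\kappa})\,\mu(E\cap W)\geq\tfrac\kappa2\,e^{-\kappa n}\mu(E)\geq e^{-2\kappa n}\mu(E).$$
Applying this $d$ times gives (b).

Define the injective linear map $\iota(x):=(x,\Theta x/R)\in\R^{w+r}$. The lattice $\iota(L(\Theta))$ has determinant $h(\Theta)$, and the points of $\iota(\Sigma(\Theta))$ have length at most $\rho:=2b\sqrt n$. Let $\Lambda$ be the lattice of rank $d$ generated by $\iota(E\cap W)$. We claim that
\begin{equation}\label{eq: det}
\det\Lambda\leq(\log n)^{6n}.
\end{equation}

Put $\lambda:=(\log n)^5$, and choose a sublattice $\Lambda_0\subset\Lambda$, possibly zero, minimizing $\lambda^{-\rank\Lambda_0}\det\Lambda_0$. (This is the usual construction of the canonical filtration; see \cite{RS}.) The minimum exists because only finitely many sublattices have determinant below a given bound. The sublattice $\Lambda_0$ is primitive, and comparison with the zero lattice gives $\det\Lambda_0\leq\lambda^n$.

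Let $\overline\Lambda$ be the projection of $\Lambda$ onto the orthogonal complement of $\Lambda_0$, and let $j$ be its rank. The preimage in $\Lambda$ of a sublattice $\Gamma\subset\overline\Lambda$ has determinant $\det\Lambda_0\cdot\det\Gamma$, so minimality gives $\det\Gamma\geq\lambda^{\rank\Gamma}$. By Theorem~\ref{th: RM} applied to $\lambda^{-1}\overline\Lambda$, the number of points of $\overline\Lambda$ of length at most $\rho$ does not exceed
$$
\tfrac32\exp\big(100\pi(\log n+2)^2\rho^2/\lambda^2\big)\leq\exp\big(Cn/\log^8n\big).
$$
Hence a subset of $E\cap W$ of measure at least $\exp(-Cn/\log^8n)\,\mu(E\cap W)$ is mapped to a single point of $\overline\Lambda$. This subset lies in a linear subspace of dimension at most $d-j+1$. By \eqref{eq: stable}, $j\leq1+Cn/\log^3n$. Since $\overline\Lambda$ contains $j$ independent vectors of length at most $\rho$, we get
$\det\Lambda=\det\Lambda_0\cdot\det\overline\Lambda\leq\lambda^n\rho^j$, and \eqref{eq: det} follows.

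The projection onto the first $w$ coordinates does not increase volumes, and maps $\Lambda$ onto a sublattice of full rank in $W\cap\Z^w$. This proves (c). Finally, adding $w-d$ suitable points of $\iota(\Sigma(\Theta))$ to $\Lambda$ produces a sublattice of full rank in $\iota(L(\Theta))$. Therefore
$$n^{\alpha n}\leq h(\Theta)\leq(\log n)^{6n}(2b\sqrt n)^{w-d},$$
which implies (d).
\end{proof}

The subspaces produced by this lemma are very rarely spanned by random vectors. To prove it, we apply the same lemma to the transposed matrix.

\begin{lemma}\label{l: low span}
Fix $\gamma>0$ and let $\gamma n\leq d\leq m-\gamma n$. The probability that $d$ independent random vectors in $\R^m$ span a subspace of dimension $d$ and height at most $(\log n)^{6n}$ is at most $\exp(-cn^2/\log^4n)$.
\end{lemma}
\begin{proof}
Let $Y$ be the $m\times d$ matrix with these columns, and put $r:=\lfloor n/\log^2n\rfloor$. By Lemma~\ref{l: regular}, outside of an event of probability $2^me^{-cr^2}$ all non-singular $d\times d$ submatrices of $Y$ are $r$--regular. Assume this, and assume that the column space $V$ of $Y$ is as in the statement.

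Let $A$ be a $d\times d$ submatrix with the largest $|\det A|$, and let $t$ be the greatest common divisor of the $d\times d$ minors. By the Smith normal form, $t$ equals both $\det L_Y$ and the index of $Y\Z^d$ in $V\cap\Z^m$. Therefore
$$
|\det A|\leq\det(Y^\top Y)^{1/2}=t\cdot\hgt V\leq t\,(\log n)^{6n}.
$$
If $t\geq d^{d/4}$, we apply Lemma~\ref{l: certificates}(a) with $L=L_Y$. Otherwise we apply Lemma~\ref{l: certificates}(b), noting that by Cramer's rule every row of $Y$ is $A^\top y$ for some $y$ with $\|y\|_\infty\leq1$. In both cases we obtain an $r\times d$ certificate $\Theta$ such that $h(\Theta)\geq n^{\gamma n/5}$ and $\Sigma(\Theta)$ contains all $m$ rows of $Y$.

For any certificate of this weight, parts (a) and (d) of Lemma~\ref{l: subspace} with $E=\Sigma(\Theta)$, together with Lemma~\ref{l: odlyzko}(b), give
$$\mu(\Sigma(\Theta))\leq e^{\kappa n}(1-\tau)^{\gamma n/5}\leq e^{-cn}.$$
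Fix a set of $d$ rows and expose them. If they are linearly independent, then by \eqref{eq: few} they leave at most $e^{6n^2/\log n}$ candidates for $\Theta$. For each candidate, the other $m-d\geq\gamma n$ rows all lie in $\Sigma(\Theta)$ with probability at most $e^{-c\gamma n^2}$. The probability in the statement is thus at most
$2^me^{-cr^2}+2^me^{6n^2/\log n-c\gamma n^2}$.
\end{proof}

For the rest of the section, $r:=\lceil n^{2/3}\rceil$. We call an $r\times m$ certificate $\Theta$ {\it $\alpha$--rich} if
$$
h(\Theta)\geq n^{\alpha n}\quad\mbox{and}\quad\nu(\Sigma(\Theta))\geq e^{-(H-2\varepsilon)n}.
$$

\begin{prop}\label{p: rich}
Fix $\alpha>0$ and let $A$ be a random $m\times m$ matrix. The probability that $A$ is non-singular, has at most $k$ atypical rows, and has all its rows in $\Sigma(\Theta)$ for some $\alpha$--rich certificate $\Theta$, is at most $\exp(-cn^2/\log^4n)$.
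\end{prop}
\begin{proof}
For each $\alpha$--rich $\Theta$, let $E_\Theta$ be the set of typical points of $\Sigma(\Theta)$, and fix a subspace $W_\Theta$ given by Lemma~\ref{l: subspace} for $E=E_\Theta$. Let $d_\Theta$ be its dimension. By Lemma~\ref{l: odlyzko}(a),
$$
|S|^{d_\Theta}e^{-(H-\varepsilon)n}\geq\mu(E_\Theta\cap W_\Theta)\geq e^{-\kappa n}e^{-(H-2\varepsilon)n}.
$$
Together with Lemma~\ref{l: subspace}(d), this gives $\gamma n\leq d_\Theta\leq m-\gamma n$, where $\gamma:=\min\big(\alpha,\varepsilon/(2\log|S|)\big)$.

For a set $I$ of $d_\Theta$ row indices, consider three events:
\begin{itemize}
\item $\Event_0(\Theta,I)$: the rows outside $I$ lie in $\Sigma(\Theta)$ and span a complement of $W_\Theta$;
\item $\Event_1(\Theta,I)$: all but at most $k$ of the rows in $I$ lie in $E_\Theta$;
\item $\Event_2(\Theta,I)$: the rows in $I$ lie in $E_\Theta$ and form a basis of $W_\Theta$.
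\end{itemize}
Among the rows of a non-singular matrix one can find a basis of a complement to any given subspace. So the event in the statement implies $\Event_0(\Theta,I)\cap\Event_1(\Theta,I)$ for some $\Theta$ and $I$. Since $\mu(E_\Theta)\geq e^{-Hn}$, Lemma~\ref{l: subspace}(b) gives
$$
\Prob(\Event_1(\Theta,I))\leq n^k\mu(E_\Theta)^{d_\Theta-k}\leq n^ke^{kHn}\mu(E_\Theta)^{d_\Theta}\leq e^{3\kappa n^2}\,\Prob(\Event_2(\Theta,I)).
$$
The event $\Event_0(\Theta,I)$ is independent of the other two. Hence the probability in the statement is at most
$$
e^{3\kappa n^2}\sum_I\;\sum_{\Theta:\;d_\Theta=|I|}\Prob\big(\Event_0(\Theta,I)\cap\Event_2(\Theta,I)\big).
$$

Fix $I$. On $\Event_0(\Theta,I)\cap\Event_2(\Theta,I)$ the rows of $A$ form a basis of $\R^m$ contained in $\Sigma(\Theta)$. By \eqref{eq: few}, a given matrix belongs to at most $e^{6rn\log n}$ of these events. Moreover, on each of them the rows in $I$ are independent and span a subspace of height at most $(\log n)^{6n}$. By Lemma~\ref{l: low span}, the last display is at most
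$$
2^m\exp\big(3n^2/\log^5n+6rn\log n-cn^2/\log^4n\big),
$$
and the last term in the exponent dominates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: height}]
Fix $\theta\in(0,1/2)$ so small that $\sum_{j\leq\lceil\theta n\rceil}\binom nj\leq e^{\varepsilon n}$, and put $\alpha:=\theta\delta/30$.

We first attach a list $\mathcal L(A)$ of certificates to each $r$--regular $m\times m$ matrix $A$. Let $G:=\Z^m/L_A$, and let $G_p$ be its $p$--primary component. For a set $P$ of at most $\lceil\theta n\rceil$ primes dividing $\det A$, define the lattice
$$
L^P:=\{x\in\Z^m:\;\mbox{the component of $Qx+L_A$ in $G_p$ is zero for all $p\in P$}\}.
$$
It contains $L_A$. At most $Q^m$ elements of $G$ are annihilated by $Q$, so
\begin{equation}\label{eq: LP}
\det L^P=\prod_{p\in P}|QG_p|\geq Q^{-m}\prod_{p\in P}p^{\val_p\det A}.
\end{equation}
Take one certificate from Lemma~\ref{l: certificates}(a) for each lattice $L^P$, and one from Lemma~\ref{l: certificates}(b). Let $\mathcal L(A)$ consist of those among them whose weight is at least $n^{\alpha n}$. As $\det A$ has fewer than $n$ prime divisors, $|\mathcal L(A)|\leq2e^{\varepsilon n}$.

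Let $x_1,\dots,x_n$ be the rows of $B$, and let $A_i$ be $B$ without row $i$. By \eqref{eq: atypical}, Lemma~\ref{l: regular} and Proposition~\ref{p: rich}, the following holds with probability at least $1-2e^{-3Hn}$: at most $k$ rows are atypical, and each non-singular $A_i$ is $r$--regular and has no $\alpha$--rich certificate in its list. Assume this, and assume that the event in the theorem occurs. We claim that
\begin{equation}\label{eq: claim}
\begin{array}{c}\mbox{for some $i$, the matrix $A_i$ is non-singular, $x_i$ is typical,}\\
\mbox{and $x_i\in\Sigma(\Theta)$ for some $\Theta\in\mathcal L(A_i)$.}\end{array}
\end{equation}
The signed maximal minors of $B$ form an integer multiple of $u$. So there is an integer $t\geq1$ with $|\det A_i|=t|u_i|$ for all $i$.

{\it Case $t\leq n^{n/10}$.} Among the typical rows choose $x_i$ with the largest $|u_i|$. Since $u$ has more than $k$ non-zero coordinates and is, up to scaling, the only relation between the rows, $u_i\neq0$ and the atypical rows are linearly independent. If $J$ is the set of their indices, then
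$$\Big\|\sum_{j\in J}u_jx_j\Big\|_\infty=\Big\|\sum_{j\notin J}u_jx_j\Big\|_\infty\leq bn|u_i|.$$
Cramer's rule, applied to a non-zero minor of order $|J|$, gives $|u_j|\leq Dn|u_i|\leq n^2|u_i|$ for $j\in J$. Thus $x_i=A_i^\top y$ with $\|y\|_\infty\leq n^2$, and $x_i\in\Sigma(\Theta)$ for the certificate from Lemma~\ref{l: certificates}(b). Its weight is at least
$$R^{-r}m^{0.49m}\,n^{-n/10-n/3}\geq n^{n/20}\geq n^{\alpha n},$$
so it belongs to $\mathcal L(A_i)$.

{\it Case $t>n^{n/10}$.} Give each prime $p\mid t$ the mass $\val_p(t)\log p$; the total mass is $\log t$. Let $P_i$ be the set of primes $p\mid t$ with $\val_pu_i\leq\val_pQ$. Since $u$ is spread, each prime dividing $t$ belongs to $P_i$ for at least $\delta n-k\geq\delta n/2$ indices $i$ of typical rows. Hence there is a typical row $x_i$ for which $P_i$ has mass at least $\frac\delta2\log t$. In particular $P_i$ is non-empty, so $u_i\neq0$ and $A_i$ is non-singular.

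Let $P$ consist of the $\lceil\theta n\rceil$ heaviest primes of $P_i$, or of all of them if there are fewer. As $|P_i|<n$, the mass of $P$ is at least $\frac{\theta\delta}2\log t$. We have $u_ix_i\in L_{A_i}$, and $\val_pu_i\leq\val_pQ$ for $p\in P$. Therefore $x_i$ lies in the lattice $L^P$ of the matrix $A_i$. By \eqref{eq: LP} and $t\mid\det A_i$, the certificate of this lattice has weight at least
$(gQ)^{-m}n^{\theta\delta n/20}\geq n^{\alpha n}$. This proves \eqref{eq: claim}.

Finally, fix $i$ and condition on an $r$--regular $A_i$ with no $\alpha$--rich certificate in its list. The row $x_i$ is independent of $A_i$, so it satisfies \eqref{eq: claim} with probability at most
$$\sum_{\Theta\in\mathcal L(A_i)}\nu(\Sigma(\Theta))\leq2e^{-(H-3\varepsilon)n}.$$
The probability in the theorem is thus at most $2ne^{-(H-3\varepsilon)n}+2e^{-3Hn}\leq e^{-(H-4\varepsilon)n}$.
\end{proof}

\section{Proof of Theorem~A}\label{s: main}

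We begin with an observation about short relations, valid for any finite support $S\subset\R$. A {\it circuit} is a minimal linearly dependent family of vectors. If $\ell$ vectors with entries in $S$ form a circuit, then the coefficient vector $y\in(\R\setminus\{0\})^\ell$ of their relation is normal to a hyperplane of $\R^\ell$ spanned by points of $S^\ell$. So, up to scaling, $y$ belongs to a finite set depending only on $S$ and $\ell$. Moreover, $\ell$ independent random vectors in $\R^n$ satisfy this relation with probability $\varrho(y)^n$, where
$$
\varrho(y):=\Prob\{y_1\xi_1+\dots+y_\ell\xi_\ell=0\}.
$$
The Kolmogorov--Rogozin inequality \cite{Rogozin} gives $\varrho(y)\leq C_1(\tau\ell)^{-1/2}$ with a universal constant $C_1$. We set
$$k_\xi:=\lceil C_1^2e^{4H}/\tau\rceil,$$
so that $\varrho(y)\leq e^{-2H}$ whenever $\ell>k_\xi$. The number $k_\xi$ depends on the probabilities of the atoms of $\xi$, and not on their positions.

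\begin{proof}[Proof of Theorem~A]
Assume first that $\xi$ is rational valued. After rescaling it is integer valued, and we use the notation of Section~\ref{s: prelim}. Write $M=M_n(\xi)$. Since $\varepsilon\in(0,H/10)$ is arbitrary, it suffices to bound the probability in the theorem by $e^{-(2H-8\varepsilon)n}$.

The rows or the columns of $M$ contain a circuit of length in $(k_\xi,k]$ with probability $O(n^ke^{-2Hn})$. We discard this event, as well as the exceptional events in \eqref{eq: atypical}, Lemma~\ref{l: spread} and Proposition~\ref{p: poor} for both $M$ and $M^\top$. It remains to bound the probability that $M$ is singular and has the following properties:
\begin{itemize}
\item at most $k$ rows and at most $k$ columns are atypical;
\item every primitive left or right null vector $v$ is spread and satisfies $\nu(v^\perp)\leq e^{-(H-3\varepsilon)n}$.
\end{itemize}
These properties are invariant under transposition. They imply that every non-zero rational right null vector has a non-zero coordinate at the index of a typical column. They also imply that the column space $V$ of $M$ satisfies $\nu(V)\leq e^{-(H-3\varepsilon)n}$.

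Suppose that $\rank M\leq n-2$. Choose a non-zero rational right null vector $v$ and a typical column $j$ with $v_j\neq0$. Then choose a non-zero rational right null vector $v'$ with $v_j'=0$, and a typical column $j'$ with $v'_{j'}\neq0$. The columns other than $j$ and $j'$ span $V$. Thus two typical columns lie in the span of the other $n-2$, and this span has $\nu$--measure at most $e^{-(H-3\varepsilon)n}$. Conditioning on the other columns and summing over $j,j'$, we bound the probability of this case by $n^2e^{-(2H-6\varepsilon)n}$.

Suppose that $\rank M=n-1$, and let $u,v$ be primitive with $u^\top M=0$ and $Mv=0$. The adjugate of $M$ is a non-zero multiple of $vu^\top$. The multiplier is an integer, because the entries of $vu^\top$ have no common divisor. Hence
$$
\|u\|_\infty\|v\|_\infty\leq(b\sqrt n)^n\leq n^{2n/3}.
$$
By transposing, at the cost of a factor $2$ in the probability, we may assume that $\|u\|_\infty\leq n^{n/3}$. Choose a typical column $j$ with $v_j\neq0$. The other columns form an $n\times(n-1)$ matrix $B$ of rank $n-1$, with left null vector $u$. For fixed $j$, the matrix $B$ therefore satisfies the event of Theorem~\ref{th: height}. Given such a $B$ with $\nu(u^\perp)\leq e^{-(H-3\varepsilon)n}$, column $j$ is a typical point of $u^\perp$ with probability at most $e^{-(H-3\varepsilon)n}$. So this case has probability at most
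$$
2n\,e^{-(H-4\varepsilon)n}e^{-(H-3\varepsilon)n}.
$$
The bounds add up to less than $e^{-(2H-8\varepsilon)n}$, as required.

It remains to treat two real values. After rescaling, the matrix is $N_s:=N+s1_n1_n^\top$, where $N$ has independent identically distributed entries in $\{0,1\}$, and we may assume that $s$ is irrational. As a function of $z$, a minor of $N_z$ of order $\ell$ has the form $a_0+a_1z$, where $a_0,a_1$ are integers and $|a_0|\leq\ell!$. It vanishes at $z=s$ only if $a_0=a_1=0$. For $\ell\leq k_\xi$ the same is true at the integer $z=s':=k_\xi!+1$. So if $N_s$ satisfies the event in the theorem, then so does $N_{s'}$. The entries of $N_{s'}$ are integers with the same $H$ and $k_\xi$, and the first part of the proof applies.
\end{proof}

From now on $\xi$ is a uniform sign, so $e^{-2H}=1/4$. Let $y\in(\R\setminus\{0\})^\ell$. If $|y_i|\neq|y_j|$ for some $i,j$, then $y_i\xi_i+y_j\xi_j$ is uniform on four values, and $\varrho(y)\leq1/4$. If all $|y_i|$ are equal, then $\varrho(y)$ is $0$ for odd $\ell$, and $\binom\ell{\ell/2}2^{-\ell}$ for even $\ell$. The latter decreases with $\ell$ and equals $63/256$ at $\ell=10$. Hence
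\begin{equation}\label{eq: list}
\varrho(y)\leq1/4\quad\mbox{unless all $|y_i|$ are equal and $\ell\in\{2,4,6,8\}$},
\end{equation}
and in these four cases $\varrho(y)=\frac12,\frac38,\frac5{16},\frac{35}{128}$, respectively. The inclusion--exclusion arguments below are as in \cite{AD,Odlyzko}.

\begin{proof}[Proof of Corollary~\ref{cor: expansion}]
Let $\mathcal V$ be the set of vectors in $\{0,\pm1\}^n$ with $2$, $4$, $6$ or $8$ non-zero coordinates, taken up to sign. By Theorem~A, the observation on circuits and \eqref{eq: list}, the probability that $M_n$ is singular and has no left or right null vector in $\mathcal V$ is $O_\varepsilon((1/4+\varepsilon)^n)$.

The set $\mathcal V$ has $2^{\ell-1}\binom n\ell$ elements with $\ell$ non-zero coordinates. So the probabilities of the events $\{M_nv=0\}$ and $\{v^\top M_n=0\}$, $v\in\mathcal V$, add up to the four terms in the statement. Two distinct events on the same side occur together with probability at most $4^{-n}$, by Lemma~\ref{l: odlyzko}(b). If $u^\top M_n=0$ and $M_nv=0$, where $u_iv_j\neq0$, then $M_n$ is determined by its entries outside row $i$ and column $j$. So two events on opposite sides occur together with probability at most $2^{1-2n}$. By Bonferroni's inequalities, the probability of the union differs from the sum by $O(n^{16}4^{-n})$.
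\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $B$ be the matrix with the given columns. By the observation on circuits and \eqref{eq: list}, some $k$ rows of $B$ are dependent with probability $O(n^k2^{-n})$. On the complement of this event we apply Lemma~\ref{l: spread} to $B^\top$ and then Theorem~\ref{th: height}, with $\varepsilon$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: span}]
Extend the sequence to independent uniform vectors $X_1,\dots,X_{n-1}$, and let $B$ be the matrix with these columns. We discard three events:
\begin{itemize}
\item $\rank B<n-1$, which has probability at most $P_n$;
\item some $k_\xi$ rows of $B$ are dependent, which has probability $O(n^{k_\xi}2^{-n})$;
\item for some sign vector $x$ the matrix $(B\,|\,x)$ satisfies the event in Theorem~A, which has probability at most $2^n(1/4+o(1))^n$.
\end{itemize}
Their total probability is at most $(1/2+o(1))^n$.

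Outside these events, let $x$ be a sign vector in the span of $X_1,\dots,X_r$, different from all $\pm X_i$. The matrix $(B\,|\,x)$ is singular and any $k_\xi$ of its rows are independent. So its columns contain a circuit of length at most $k_\xi$. As $B$ has full rank, this circuit is the unique representation $x=\sum_{i\in I}y_iX_i$, where $I\subset\{1,\dots,r\}$, $2\leq|I|<k_\xi$, and $y$ belongs to a fixed finite set.

For given $I$ and $y$, the sum $\sum_{i\in I}y_iX_i$ is a sign vector with probability $(2\varrho(y,-1))^n$. By \eqref{eq: list}, this equals $(3/4)^n$ for $y\in\{\pm1\}^3$, equals $(5/8)^n$ for $y\in\{\pm1\}^5$, and is at most $(35/64)^n$ otherwise. Up to an error $O(n^5(5/8)^n)$, the required probability is therefore that of the union of the $4\binom r3$ events
$$\{X_i\pm X_j\pm X_l\in\{-1,1\}^n\},\qquad i<j<l\leq r.$$

Consider two distinct events of this family. In a given coordinate each condition fails with probability $1/4$. If the two triples share at most one index, the conditions are independent, and both hold with probability $9/16$. For the remaining $O(n^4)$ pairs, both conditions fail with probability at most $1/8$, so both hold with probability at most $5/8$. By Bonferroni's inequalities, the union has probability
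$4\binom r3(3/4)^n+O\big(n^6(9/16)^n+n^4(5/8)^n\big)$.
\end{proof}

\end{document}
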